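\documentclass[letterpaper,12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\dist}{\operatorname{dist}}

\title{\bf Failure of partial regularity for Lagrangian mean curvature equation with H\"older phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In high dimensions we construct Lipschitz viscosity solutions to the Lagrangian mean curvature equation whose singular set fills all but an arbitrarily small fraction of the domain. The phase is H\"older continuous and arbitrarily close to a subcritical constant. No $C^2$ function touches the solution, from either side, at any point of this set, and the Hessian of the solution is not a measure. As an application, viscosity solutions with Lipschitz phase obey neither the area bound of calibrated geometry nor any Hessian estimate in measure that involves only a small H\"older norm of the phase.
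\end{abstract}

\section{Introduction}

We are concerned with the size of the singular set of viscosity solutions to the Lagrangian mean curvature equation
\begin{equation}\label{eq}
F(D^2u):=\arctan\lambda_1+\cdots+\arctan\lambda_n=\phi(x),
\end{equation}
in which $\lambda_1\ge\cdots\ge\lambda_n$ denote the eigenvalues of $D^2u$. For smooth $u$, the phase $\phi$ is the Lagrangian angle of the graph $(x,Du)$, and its gradient along the graph determines the mean curvature. A constant phase gives the special Lagrangian equation, whose graphs are calibrated (Harvey-Lawson \cite{HL82}). The phase is supercritical, critical or subcritical according as $|\phi|$ is larger than, equal to or smaller than $(n-2)\frac\pi2$. The level sets of $F$ lose their convexity in the last case (Yuan \cite{Yua06}).

Zhou \cite{Zho23} bounded the Hessian of convex solutions and of supercritical solutions in terms of the Lipschitz norm of $\phi$. Ding \cite{Din24} and Chen-Zhou-Zhu \cite{CZZ26} carried the Lipschitz theory down to the critical phase. Singular solutions do exist for H\"older phases (Bhattacharya \cite{Bha21}) and for constant subcritical phases. Outside the Lipschitz critical and supercritical range, the natural question is therefore partial regularity: is a solution twice differentiable almost everywhere? To our knowledge, all the singular solutions found so far are. We show that the answer is negative. Below, periodic means $\mathbb Z^n$-periodic.

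\begin{theorem}[Singular set of almost full measure]\label{thm1}
There exist an integer $n_0$ and an exponent $\alpha\in(0,1)$ with the following property. Let $n\ge n_0$, $|\Theta|\le(n-n_0)\frac\pi2$ and $\varepsilon\in(0,1)$. Then there are a periodic phase $\phi$ and a closed periodic set $S\subset\R^n$ with
\[
\|\phi-\Theta\|_{C^\alpha(\R^n)}<\varepsilon,\qquad \phi=\Theta\ \text{ on }S,\qquad \big|[0,1]^n\setminus S\big|<\varepsilon,
\]
and a viscosity solution $u$ of \eqref{eq} in $\R^n$, the sum of a quadratic form and a periodic Lipschitz function, such that
\begin{itemize}
\item[(a)] no $C^2$ function touches $u$ from above or from below at any point of $S$. In particular, $u$ is twice differentiable at no point of $S$;
\item[(b)] $D^2u$ is not a locally finite measure.
\end{itemize}
\end{theorem}

The solution is a limit of solutions with Lipschitz phases, which gives the following application.

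\begin{theorem}[No estimate in measure]\label{thm2}
Let $n,\alpha,\Theta,\varepsilon$ be as in Theorem \ref{thm1}. There are periodic Lipschitz phases $\phi_k$ with $\|\phi_k-\Theta\|_{C^\alpha}<\varepsilon$, a quadratic form $P$, and viscosity solutions $u_k$ of $F(D^2u_k)=\phi_k$ with $u_k-P$ periodic and bounded in $C^{0,1}$, such that
\begin{itemize}
\item[(a)] the total variation of $D^2u_k$ in $(0,1)^n$ tends to $+\infty$;
\item[(b)] for each $t>0$ and all large $k$, the points $x\in[0,1]^n$ at which a paraboloid with Hessian $\pm tI$ touches $u_k$ from above or below in $B_1(x)$ form a set of measure less than $\varepsilon$.
\end{itemize}
\end{theorem}

Both results come from a construction that does not involve the arctangent.

\begin{theorem}[Saddle function]\label{thm3}
There exist an integer $p$ and $\beta\in(0,1]$ with the following property. Let $m=2p-1$ and $\varepsilon\in(0,1)$. Then there are a closed periodic set $S\subset\R^m$ with $|[0,1]^m\setminus S|<\varepsilon$, a constant $c>0$, and a function $v$, the sum of a quadratic form and a periodic Lipschitz function, such that with $d=\dist(\cdot,S)$,
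\begin{itemize}
\item[(i)] $\lambda_p(D^2v)\ge c\,d^{-\beta}$ and $\lambda_{p+1}(D^2v)\le-c\,d^{-\beta}$ in $\R^m\setminus S$, in the viscosity sense;
\item[(ii)] no $C^2$ function touches $v$ from above or from below at any point of $S$;
\item[(iii)] if $w$ is continuous and $|w-v|\le Cd^3$, then $D^2w$ is not a finite measure in $(0,1)^m$.
\end{itemize}
\end{theorem}

Nothing of this kind happens on supercritical phases. There a solution is locally semiconvex or semiconcave, hence twice differentiable almost everywhere. For H\"older $\phi$, the small perturbation theorem of Savin \cite{Sav07}, in the form given by Fan \cite{Fan25}, then makes it $C^2$ off a closed null set. Nor does it happen for uniformly elliptic equations, see Lin \cite{Lin86}, Trudinger \cite{Tru89} and Armstrong-Silvestre-Smart \cite{ASS12}.

Part (a) of Theorem \ref{thm2} should be compared with the calibration inequality. If $u=P+(\text{periodic})$ is $C^2$ and $|F(D^2u)-\Theta|\le\varepsilon$, then the mean of $\det(I+iD^2u)$ equals $\det(I+iD^2P)$. So the area of the gradient graph over a unit cube is at most $|\det(I+iD^2P)|/\cos\varepsilon$. Viscosity solutions violate this bound by an arbitrary amount. The examples are also not an effect of nonuniqueness. If $\Theta$ is none of the values $(n-2j)\frac\pi2$ and $\varepsilon$ is small, the comparison principle of Cirant-Payne \cite{CP21} applies, and $u$ is the only solution with its boundary values on any ball.

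We remark that our $n_0$ is large and our $\alpha$ is small. We do not decide whether a single solution with constant or Lipschitz phase can have a singular set of positive measure. Theorem \ref{thm2} shows that a proof of the contrary cannot be stable under $C^\alpha$ perturbations of the phase.

For constant critical and supercritical phases, Hessian estimates are due to Warren-Yuan \cite{WY09} and Wang-Yuan \cite{WY14}. Convex viscosity solutions were treated by Chen-Shankar-Yuan \cite{CSY23} for constant phase and by Bhattacharya-Shankar \cite{BS23} for variable phase. On constant subcritical phases, Nadirashvili-Vl\u{a}du\c{t} \cite{NV10} and Wang-Yuan \cite{WY13} found $C^1$ solutions that are not $C^{1,1}$. Mooney-Savin \cite{MS24} found Lipschitz solutions whose gradient jumps across a surface, and Mooney-Shankar \cite{MSh25} extended these to all subcritical phases. Fan \cite{Fan26} showed that the latter examples are not in $W^{2,1}$. All of these solutions are semiconvex up to sign, so their Hessians are measures and their singular sets are null. Bhattacharya-Orriols-Skorobogatova \cite{BOS26} constructed a singular $C^{1,1}$ solution in dimension five and proved sharp partial regularity within that class. Fan-Li-Wang \cite{FLW26} disproved gradient estimates in terms of the oscillation, and Bhattacharya-Ogden \cite{BO26} obtained nonuniqueness for continuous phases with piecewise smooth solutions. Outside the Lagrangian setting, Le-Sun-Tran \cite{LST26} constructed solutions of unbounded variation for uniformly elliptic equations in nondivergence form.

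Let us describe the idea of the proof. When $p$ eigenvalues are very positive and $p-1$ are very negative, the phase is close to $\frac\pi2$ whatever their sizes. We would like to perturb a saddle quadratic so that all its eigenvalues grow on most of a cube, and then repeat at smaller scales. Smooth perturbations cannot do this, because the integral of $\det D^2v$ is fixed. Across a convex corner, however, the gradient graph has a vertical part, which carries a share of the determinant and cannot be touched from above. Mooney-Savin \cite{MS24} discovered that the phase on such a part may be lower than the prescribed one. We make it lower by about $\pi$. The vertical part then carries determinant of the opposite sign, and the smooth part receives a surplus. This is reminiscent of $q$-convex functions with corners, which need not be smoothable (Diederich-Forn{\ae}ss \cite{DF85}).

For the iteration, a surplus of determinant is not enough. We need a gain in the mean of its \emph{logarithm}, so the gain must exceed the cost of all the distortions that produce it. This is where the dimension enters. A long triangular chain of variables, of the type familiar from nilpotent Hessians \cite{BE05}, concentrates the surplus at almost no cost. Laminates, used as in M\"uller-\v{S}ver\'ak \cite{MS03} and Conti-Faraco-Maggi \cite{CFM05}, then share the gain among all the eigenvalues. A large deviation estimate controls the iteration, and a penalization turns the resulting inequalities into an equation with H\"older phase.

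\begin{notation}
For a matrix $X$, $|X|$ is the operator norm and $X[\nu]=\nu\cdot X\nu$. Touching is understood locally unless a ball is specified. We fix an even smooth function $0\le\omega\le1$ with $\omega=1$ on $[-1,1]$ and support in $[-2,2]$. The constants $c,C>0$ may change from line to line, and letters introduced inside a proof are local to that proof.
\end{notation}

\section{Saddle functions with exploding Hessian}

We begin with the linear algebra and the class of perturbations. Write $p=L+2$, so that $m=2L+3$. The integer $L$ is chosen in Section \ref{sec21}. For a symmetric $m\times m$ matrix let
\[
\gap X=\min\{\lambda_p(X),-\lambda_{p+1}(X)\},\qquad \cM=\{X:\gap X>0\}.
\]
The gap is $1$-Lipschitz, and it equals $|X^{-1}|^{-1}$ on $\cM$. We use the coordinates $(s,z)$ on $\R^m$, where $z=(\xi_0,\eta_0,\dots,\xi_L,\eta_L)$, and we set
\[
P_0=\tfrac12s^2+\sum_{i=0}^L\xi_i\eta_i,\qquad A_0=D^2P_0\in\cM,\qquad \mathbf I=(0,1)^m .
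\]
The eigenvalues of $A_0$ are $\pm1$. Hence every $X\in\cM$ can be written as
\begin{equation}\label{frame}
X=g^TA_0g,\qquad |g|^2=|X|,\quad |g^{-1}|^{-2}=\gap X .
\end{equation}

A continuous function $v$ is \emph{$\mu$-saddle} at $x$ if $\lambda_p(D^2\varphi(x))\ge\mu$ for every $C^2$ function $\varphi$ touching $v$ from above at $x$, and $\lambda_{p+1}(D^2\varphi(x))\le-\mu$ for every one touching from below. For $v\in C^2$ this means $\gap D^2v\ge\mu$. If $v$ is $\mu$-saddle with $\mu>0$, then $v+e$ is $(\mu-|D^2e|)$-saddle for $e\in C^2$, and $v\circ T$ is $\mu|T^{-1}|^{-2}$-saddle for an invertible linear map $T$. Being $\mu$-saddle in an open set is preserved under uniform limits.

A \emph{pattern} is a compactly supported Lipschitz function $\chi$ on $\R^m$ with two properties. First, $P_0+\chi$ is $c$-saddle everywhere for some $c>0$. Second, $\chi$ is smooth, with bounded second and third derivatives, outside a set $\Sigma$ which is a finite union of compact pieces of smooth hypersurfaces. Integrals of functions of $D^2\chi$ are always taken over the complement of $\Sigma$.

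\subsection{A gain in the determinant}\label{sec21}

\begin{proposition}\label{det}
For some $L$ there is a pattern $\chi$ with
\[
\int_{\R^m}\log|\det D^2(P_0+\chi)|>0 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} We construct a planar profile. For functions $k(t)$ and $U(\sigma,\xi)$ let
\[
\mathcal D_k[U]=U_{\sigma\sigma}+k(U_\sigma)\,(U_{\sigma\sigma}U_{\xi\xi}-U_{\sigma\xi}^2).
\]
Fix a smooth even convex function $b_0$ with $b_0''\le2$ and $b_0(\xi)=|\xi|$ for $|\xi|\ge1$. Given $a\ge1$, put $R=C_0a$ and $H=\frac1{20}e^{a^2}$. For $X,\Lambda\ge2R$ define
\[
b(\xi)=-Hb_0(\xi)\,\omega(\xi/X),\qquad h_1=a|\sigma|\,\omega(\sigma/R)\,\omega(\xi/R),\qquad h_2=\omega(\sigma/\Lambda)\,b(\xi).
\]
The absolute constant $C_0\ge1$ is chosen so that $|D^2h_1|\le\frac1{10}$ for $\sigma\neq0$. We have
\begin{equation}\label{b}
\begin{gathered}
-2H\le b''\le0\ \text{ for }|\xi|\le1,\qquad b''=0\ \text{ for }1\le|\xi|\le X,\\
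|b''|\le \frac{CH}X\ \text{ for }|\xi|\ge X,\qquad \int_{|\xi|\ge X}b''=-\int_{|\xi|\le1}b''=2H .
\end{gathered}
\end{equation}
Consider the family
\[
U_\ell=\tfrac12\sigma^2+\ell_1h_1+\ell_2h_2,\qquad \ell\in\cL=([0,1]\times\{0\})\cup(\{1\}\times[0,1]),
\]
in which the corner $h_1$ is switched on before the fold $h_2$. Both $h_1$ and $h_2$ are supported in $\Pi=\{|\sigma|\le2\Lambda,\ |\xi|\le2X\}$. We claim that $a,X,\Lambda$ and an integer $N$ can be chosen so that, with
\[
k(t)=(1-t^2/N)^N,
\]
the following hold for $\ell\in\cL$ and $\sigma\ne0$:
\begin{equation}\label{prof}
|\partial_\sigma U_\ell|\le\tfrac12\sqrt N,\qquad \partial_\sigma^2U_\ell\ge\tfrac12,\qquad \mathcal D_k[U_\ell]\ge\tfrac14\qquad\text{in }\Pi,
\end{equation}
\begin{equation}\label{gain}
\int_\Pi\log\mathcal D_k[U_{(1,1)}]>0 .
\end{equation}
Since $k(t)\to e^{-t^2}$ locally uniformly as $N\to\infty$, it is enough to prove $\partial^2_\sigma U_\ell\ge\frac12$, $\mathcal D\ge\frac12$ and \eqref{gain} for $\mathcal D=\mathcal D_{e^{-t^2}}[U_\ell]$. We choose $a$, then $X$, then $\Lambda$.

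Suppose first that $|\sigma|\le\Lambda$, and put $t=\partial_\sigma U_\ell$. Here $D^2U_\ell=\operatorname{diag}(1,\ell_2b'')+\ell_1D^2h_1$, so $0.9\le\partial_\sigma^2U_\ell\le1.1$. We have
\[
e^{-t^2}\ell_2|b''|\le\tfrac1{10}.
\]
For $|\xi|\ge1$ this holds once $X$ is large. If $|\xi|\le1$ and $\ell_2>0$, then $\ell_1=1$. Thus $t$ is increasing in $\sigma$ and jumps from $-a$ to $a$ at $\sigma=0$. So $|t|\ge a$, and the bound follows from the choice of $H$. Consequently $\mathcal D\ge0.9-1.1\cdot0.2-0.01>\frac12$.

If $\Lambda\le|\sigma|\le2\Lambda$, then $\partial_\sigma^2U_\ell=1+O(\Lambda^{-2})$, $|t|\ge\Lambda/2$ and $D^2U_\ell=O(1)$, with constants depending on $a$ and $X$. Hence $\mathcal D=1+O(\Lambda^{-2})$ there.

Now take $\ell=(1,1)$ and integrate $\log\mathcal D$. The square $|\sigma|,|\xi|\le2R$ contributes at least $-16R^2$. The part $|\sigma|\ge\Lambda$ of $\Pi$ contributes $O(\Lambda^{-1})$. In the rest of $\Pi$ we have $\mathcal D=1+e^{-\sigma^2}b''$. By \eqref{b}, its portion $|\xi|\le1$ contributes at least $-4H\int_{|\sigma|\ge a}e^{-\sigma^2}\ge-1$. By \eqref{b} and the inequality $\log(1+y)\ge y-y^2$ for $|y|\le\frac1{10}$, its portion $|\xi|\ge X$ contributes at least
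\[
2H\int_{-1}^1e^{-\sigma^2}d\sigma-\frac{CH^2}{X}\ge2H-1
\]
for large $X$. Altogether, for large $\Lambda$,
\[
\int_\Pi\log\mathcal D\ \ge\ \tfrac1{10}e^{a^2}-16C_0^2a^2-3,
\]
which is positive if $a$ was chosen large. This proves the claim.

\medskip
\textbf{Step 2.} We realize $\mathcal D_k$ as a Hessian determinant. Let $L=2N$ and $\theta_i(t)=1+(-1)^it/\sqrt N$, so that $\theta_1\cdots\theta_L=k$. Define the quadratic forms $Q_t$ and $q$ by
\[
Q_t(z)=\sum_{i=0}^L\xi_i\eta_i+\sum_{i=1}^L\theta_i(t)\,\eta_{i-1}\xi_i-\tfrac12\eta_0\eta_L=Q_0(z)-t\,q(z).
\]
For $i\ge1$ set $\tilde\eta_i=\eta_i+\theta_i\eta_{i-1}$. Since $L$ is even, solving these relations gives $\eta_L=k\eta_0+\sum_{i\ge1}c_i\tilde\eta_i$ with polynomials $c_i(t)$. With $\tilde\xi_i=\xi_i-\frac12c_i\eta_0$ we obtain
\begin{equation}\label{normal}
Q_t=\xi_0\eta_0-\tfrac12k(t)\eta_0^2+\sum_{i=1}^L\tilde\xi_i\tilde\eta_i .
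\end{equation}
This linear change of variables has determinant $1$ and fixes $\xi_0$ and $\eta_0$.

Let $\sigma=s-q(z)$, and let $J$ be the Jacobian matrix of the map $(s,z)\mapsto(\sigma,z)$, so $\det J=1$. For a function $v=Q_0(z)+U(\sigma,z)$, the chain rule gives
\begin{equation}\label{chain}
D^2v=J^T\big(D^2U+0\oplus D^2Q_t\big)J,\qquad t=U_\sigma .
\end{equation}
If $U$ depends only on $(\sigma,\xi)$ with $\xi=\xi_0$, then by \eqref{normal} the matrix in parentheses is congruent, through a matrix of determinant $1$, to the direct sum of
\[
\begin{pmatrix}U_{\sigma\sigma}&U_{\sigma\xi}&0\\ U_{\sigma\xi}&U_{\xi\xi}&1\\0&1&-k(t)\end{pmatrix}
\quad\text{and $L$ copies of}\quad\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
The first matrix has determinant $-\mathcal D_k[U]$. When $k(t)$, $U_{\sigma\sigma}$ and $\mathcal D_k[U]$ are positive, the Schur complement of its last entry is positive definite. In that case $D^2v\in\cM$ and $|\det D^2v|=\mathcal D_k[U]$. In particular, the function
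\[
v_*=Q_0(z)+\tfrac12\sigma^2
\]
has $|\det D^2v_*|=1$.

\medskip
\textbf{Step 3.} We make a compactly supported modification of $v_*$. Let $z'$ denote the $2L+1$ components of $z$ other than $\xi_0$. By \eqref{prof} and \eqref{gain}, there is a smooth map $\ell:\R^{2L+1}\to\cL$, compactly supported in $(-1,1)^{2L+1}$, for which
\[
\gamma_*=\int\!\!\int_\Pi\log\mathcal D_k[U_{\ell(z')}]\,d\sigma\,d\xi\,dz'>0 .
\]
Indeed, it suffices that $\ell=(1,1)$ on most of that cube. For large $Y>2X$ put
\[
h(\sigma,z)=\ell_1(z'/Y)\,h_1(\sigma,\xi_0)+\ell_2(z'/Y)\,h_2(\sigma,\xi_0).
\]
This function is supported in $\cK=\{|\sigma|\le2\Lambda,\ |z|_\infty\le Y\}$. Let $U=\frac12\sigma^2+h$ and $v=Q_0+U=v_*+h$.

For $\sigma\ne0$, the matrix $D^2U$ differs by $O(1/Y)$ from the one computed with $\ell$ frozen. By \eqref{prof} and Step 2, the frozen matrices $D^2U+0\oplus D^2Q_t$ stay in a compact subset of $\cM$ that does not depend on $Y$. So for large $Y$ we have $\gap D^2v\ge c>0$ in $\cK\setminus\{\sigma=0\}$, and
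\[
\gamma_0:=\int_\cK\log|\det D^2v|=Y^{2L+1}\big(\gamma_*+O(1/Y)\big)>0 .
\]

We check that $v$ is also $c$-saddle, for a smaller $c$, at the points of $\cK$ where $\sigma=0$. Near such a point,
\[
U=U^0+a_1(z)|\sigma|,\qquad U^0=\tfrac12\sigma^2+\ell_2(z'/Y)\,b(\xi_0),
\]
where $a_1$ is smooth and $0\le a_1\le a$.

\textbf{Case 1.} A test function touches $v$ from above. Then $a_1=0$ at the point, and so $Da_1=0$ there. The test function therefore touches the smooth function $Q_0+U^0$ from above. The Hessian of $Q_0+U^0$ at the point is the limit of $D^2v$ as $\sigma\to0$, so it has gap at least $c$. Thus the test function has $\lambda_p\ge c$.

\textbf{Case 2.} A test function $Q_0+\tilde U(\sigma,z)$ touches $v$ from below. Then $t=\tilde U_\sigma\in[-a,a]$ and $D_z^2\tilde U\le D^2_zU^0$ at the point. On the subspace $\{d\sigma=d\xi_0=0\}$ it follows that
\[
D^2\tilde U+0\oplus D^2Q_t\le D^2Q_t+O(1/Y).
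\]
By \eqref{normal}, the restriction of $Q_t$ to $\{\xi_0=0\}$ has $L+1=m-p$ negative directions. This is uniform for $|t|\le a$, because $k>0$ there. By \eqref{chain}, the test function has $\lambda_{p+1}\le-c$ once $Y$ is large.

We now fix $Y$. The matrix in parentheses in \eqref{chain} has no explicit dependence on $z$. Hence the same conclusions hold for $v_*+h(\sigma,z-z_0)$ on $\cK+(0,z_0)$, for every $z_0$. The gain $\gamma_0$ is the same, and only $c$ depends on $z_0$.

\medskip
\textbf{Step 4.} We place many copies of $v_*$ inside a smooth perturbation of $P_0$, at a small cost. Let $G$ be a smooth $4$-periodic function with $G(y)=y$ on $[-1,1]$, and write $G_r(y)=rG(y/r)$. For numbers $T_1\ge\cdots\ge T_{L+1}\ge2\Lambda+1$ and integer multiples $X_1,\dots,X_L$ of $Y$, define
\begin{align*}
g_i(t,z)&=\theta_i(t)\,\omega(t/T_i)\,G_Y(\eta_{i-1})\,G_{X_i}(\xi_i),\qquad 1\le i\le L,\\
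g_{L+1}(t,z)&=-\tfrac12\,\omega(t/T_{L+1})\,G_Y(\eta_0)\,G_Y(\eta_L).
\end{align*}
For the moment let $\zeta\in[0,1]$ be a constant, and set
\[
w(t,z)=-\tfrac12t^2+\sum_{i=0}^L\xi_i\eta_i+\zeta\sum_{i=1}^{L+1}g_i,\qquad \rho=-w_{tt},\qquad \tau=|\det D_z^2w| .
\]
Given $\varepsilon>0$, we claim that the parameters can be chosen so that, for all $z$ and $\zeta$,
\begin{equation}\label{cheap}
|\rho-1|\le\tfrac14,\qquad |\tau-1|\le\tfrac14,\qquad \int_\R\big(|\tau-1|+|\rho-1|^2\big)\,dt\le\varepsilon .
\end{equation}

The only nonzero entry of $D^2_zw$ in the row $\xi_0$ is a $1$ in the column $\eta_0$. So we may delete both variables without changing $\tau$. What remains is tridiagonal in the order $\xi_1,\eta_1,\dots,\xi_L,\eta_L$, and its $(\xi_i,\eta_i)$ entries equal $1$. Let $M_i$ and $M_i'$ be the determinants of its lower right blocks starting at $\xi_i$ and at $\eta_i$, and let $M_{L+1}=1$. Then
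\[
M_i=\zeta\,(\partial_{\xi_i}^2g_i)\,M_i'-M_{i+1},\qquad\text{so}\qquad |\tau-1|\le\sum_{i=1}^L|\partial^2_{\xi_i}g_i|\,|M_i'| .
\]
The determinant $M_i'$ involves only $g_{i+1},\dots,g_{L+1}$, and it is bounded in terms of their parameters. It vanishes for $|t|\ge2T_{i+1}$, because its first row does. Moreover,
\[
|\partial^2_{\xi_i}g_i|\le\frac{C(1+|t|)Y}{X_i},\qquad |\partial_t^2g_i|\le\frac{CYX_i}{T_i}\mathbf 1_{\{|t|\le2T_i\}},\qquad |\partial_t^2g_{L+1}|\le \frac{CY^2}{T_{L+1}^2}\mathbf 1_{\{|t|\le2T_{L+1}\}} .
\]
We obtain \eqref{cheap} by taking $T_{L+1},X_L,T_L,\dots,X_1,T_1$ large, in this order.

Since $\tau$ does not vanish for $0\le\zeta\le1$, the matrix $D^2_zw$ has $L+1$ eigenvalues of each sign, as it does for $\zeta=0$. Also $\int(\rho-1)\,dt=0$ and $\rho\log\rho\le(\rho-1)+(\rho-1)^2$. Thus \eqref{cheap} gives
\begin{equation}\label{cost}
\int_\R\rho\log(\tau/\rho)\,dt\ge-2\varepsilon .
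\end{equation}

Now replace the constant $\zeta$ by $\zeta(z)=\prod_j\omega(2z_j/B)$, with $B$ large. This changes $D_z^2w$ by $O(1/B)$, and only for $|t|\le2T_1$. So the signature persists, and \eqref{cost} holds for every $z$ with $3\varepsilon$ in place of $2\varepsilon$. Define the partial Legendre transform
\[
v_0(s,z)=\max_t\,\{st+w(t,z)\}.
\]
It is smooth and equals $P_0$ outside a compact set. The maximizer is given by $s=-w_t$, so $ds=\rho\,dt$ for fixed $z$, and
\[
D^2v_0[(\dot s,\dot z)]=\rho^{-1}(\dot s+w_{tz}\cdot\dot z)^2+D_z^2w[\dot z].
\]
Therefore $D^2v_0\in\cM$, $|\det D^2v_0|=\tau/\rho$, and
\[
\int_{\R^m}\log|\det D^2v_0|\ge-3\varepsilon\,(2B)^{2L+2}.
\]

If $\zeta=1$, $|t|\le2\Lambda+1$, $|\eta_i|\le Y$ for all $i$, and $|\xi_i|\le X_i$ for $i\ge1$, then $w=-\frac12t^2+Q_t(z)$. There $t=\sigma$ and $v_0=v_*$. Translating $z$ by a period of the $g_i$ changes $w$ and $v_0$ only by an affine function of $z$, as long as $\zeta=1$. The variables $\eta_i$ have period $4Y$, the variables $\xi_i$ with $i\ge1$ have period $4X_i$, and $\xi_0$ is unrestricted. So for large $B$, the region $\{|z|_\infty\le B/2\}$ has room for at least $(B/4Y)^{2L+2}$ nonoverlapping copies of the modification from Step 3.

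We insert these copies into $v_0$ and call the result $P_0+\chi$. Then $\chi$ is a pattern, and
\[
\int_{\R^m}\log|\det D^2(P_0+\chi)|\ge B^{2L+2}\Big(\gamma_0(4Y)^{-2L-2}-3\cdot2^{2L+2}\varepsilon\Big).
\]
The numbers $\gamma_0$, $Y$ and $L$ were fixed before $\varepsilon$. So the right side is positive for small $\varepsilon$.
\end{proof}

\subsection{A gain in every eigenvalue}

From now on $L$ is fixed as in Proposition \ref{det}.

\begin{proposition}\label{gapgain}
There is a pattern $\chi$, compactly supported in $\mathbf I$, with
\[
\int_{\mathbf I}\log\gap D^2(P_0+\chi)>0 .
\]
\end{proposition}

\begin{proof}
Let $v=P_0+\chi$ come from Proposition \ref{det}. After replacing $\chi$ by $r^2\chi((x-x_0)/r)$, we may assume that it is supported in $\mathbf I$. Fix $\varepsilon>0$. For each $x\in\mathbf I\setminus\Sigma$, apply Lemma \ref{lam} of the appendix to $A=D^2v(x)$. Rescale the function it provides to a small cube centered at $x$, and add it to $v$. If the cube is small enough, the new Hessian stays in $\cM$, and the mean of its $\log\gap$ over the cube is at least the mean of $\frac1m\log|\det D^2v|$ minus $2\varepsilon$.

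By Vitali's theorem, finitely many disjoint such cubes cover $\mathbf I\setminus\Sigma$ up to measure $\varepsilon$. On the remainder, $\log\gap D^2v$ and $\log|\det D^2v|$ are bounded independently of $\varepsilon$. The modified function is again $P_0$ plus a pattern. The integral of its $\log\gap$ is at least $\frac1m\int_{\mathbf I}\log|\det D^2v|-C\varepsilon$, which is positive for small $\varepsilon$.
\end{proof}

\subsection{Iteration: proof of Theorem \ref{thm3}}

\begin{proof}
Let $\chi$ be the pattern of Proposition \ref{gapgain}. Choose $c_0>0$ so that $P_0+\chi$ is $2c_0$-saddle, and write $2\gamma=\int_{\mathbf I}\log\gap D^2(P_0+\chi)$. Fix $\psi\in C_c^\infty(\mathbf I)$ with $0\le\psi\le1$ and $\psi=1$ near the support of $\chi$. Let $\delta$ be a small power of $\frac12$, depending only on $\chi$ and $\psi$. In Step 1, $C$ does not depend on $\delta$.

\medskip
\textbf{Step 1.} We define a tree of cells. A \emph{cell} is an open parallelepiped $\Omega=\Phi(\mathbf I)$, where $\Phi(y)=x_0+\rho T^{-1}y$, together with a smooth function $f_\Omega$ on $\Omega$ such that
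\[
\rho^{-2}f_\Omega\circ\Phi=P_0+e,\qquad |D^2e|,\ |D^3e|\le\delta^{1/2}\quad\text{in }\mathbf I .
\]
We put $\chi_\Omega=\rho^2\chi\circ\Phi^{-1}$. The cell of generation $0$ is $\mathbf I$, with $\Phi=\mathrm{id}$, $\rho=1$ and $f_{\mathbf I}=P_0$.

The children of a cell $\Omega$ are defined as follows. The function $E=P_0+e+\chi$ is $c_0$-saddle, and $|D^2E|,|D^3E|\le C$ off $\Sigma$. Let $W$ run over the maximal open dyadic cubes in $\mathbf I\setminus\Sigma$ of side at most $\delta$. At the center of $W$, write $D^2E=g^TA_0g$ as in \eqref{frame}, so that $|g|,|g^{-1}|\le C$. Take a Whitney decomposition of the parallelepiped $gW$ into cubes $y'+\rho'\mathbf I$, each at distance between $\rho'$ and $C\rho'$ from the complement of $gW$. Note that $\rho'\le C\delta$. Each such cube gives a child $\Omega'$, with
\[
\Phi'(y)=\Phi\big(g^{-1}(y'+\rho'y)\big),\qquad T'=gT,\qquad \text{scale }\rho\rho',\qquad f_{\Omega'}=f_\Omega+\chi_\Omega .
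\]
In the coordinates of the child, the Hessian is $A_0+O(\delta)$ and the third derivatives are $O(\delta)$. So $\Omega'$ is a cell. The children are disjoint and cover almost all of $\Omega$.

Define $\mu_{\mathbf I}=r_{\mathbf I}=1$, and inductively
\[
\mu_{\Omega'}=\mu_\Omega\,|g^{-1}|^{-2},\qquad r_{\Omega'}=r_\Omega\,\rho'/|g| .
\]
Then $\mu_\Omega\le|T^{-1}|^{-2}$ and $r_\Omega\le\rho/|T|$. This gives the following facts.
\begin{itemize}
\item[(A)] The function $f_\Omega+\chi_\Omega$ is $c_0\mu_\Omega$-saddle in $\Omega$.
\item[(B)] A child $\Omega'$ contains a ball of radius $\frac12r_{\Omega'}$, and $\dist(\Omega',\R^m\setminus\Omega)\ge r_{\Omega'}$.
\item[(C)] In generation $j$ we have $\rho\le2^{-j}$ and $\rho|T|\le2^{-j}$. Hence $\|\chi_\Omega\|_{C^{0,1}}\le C2^{-j}$.
\end{itemize}

We also have $|\log(\mu_{\Omega'}/\mu_\Omega)|\le C$ and, summing over the children,
\begin{equation}\label{drift}
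\sum_{\Omega'}\frac{|\Omega'|}{|\Omega|}\log\frac{\mu_{\Omega'}}{\mu_\Omega}\ge2\gamma-C\delta^{1/2}\ge\gamma,\qquad
\sum_{\Omega'}\frac{|\Omega'|}{|\Omega|}\Big(\frac{r_\Omega}{r_{\Omega'}}\Big)^{1/2}\le C_1,
\end{equation}
where $C_1\ge1$ depends only on $\chi$ and $\delta$. The first inequality holds because on each $W$ the number $|g^{-1}|^{-2}$ is within $C\delta^{1/2}$ of $\gap D^2(P_0+\chi)$. For the second, the cubes $W$ of side $l<\delta$ lie within $Cl$ of $\Sigma$, so their total volume is at most $Cl$. If $W$ has side $l$, the Whitney cubes of side $\rho'$ fill at most a fraction $C\rho'/l$ of $gW$. Summing over dyadic values of $\rho'$ and $l$ gives the bound.

\medskip
\textbf{Step 2.} We select the good cells. Almost every $x\in\mathbf I$ lies in one cell of each generation $j$. Let $\mu_j(x)$ and $r_j(x)$ be the numbers attached to that cell. By \eqref{drift} and Taylor expansion, there is a small $\kappa>0$ with
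\[
\sum_{\Omega'}\frac{|\Omega'|}{|\Omega|}\Big(\frac{\mu_{\Omega'}}{\mu_\Omega}\Big)^{-\kappa}\le1-\kappa\gamma+C\kappa^2\le e^{-\kappa\gamma/2}.
\]
Hence $\int_{\mathbf I}\mu_j^{-\kappa}\le e^{-\kappa\gamma j/2}$ and $\int_{\mathbf I}r_j^{-1/2}\le C_1^j$. Given $K\ge1$, call a cell \emph{good} if it and all its ancestors satisfy
\begin{equation}\label{good}
\mu_\Omega\ge K^{-1}e^{\gamma j/4},\qquad r_\Omega\ge K^{-1}(2C_1)^{-2j},
\end{equation}
where $j$ is the generation of $\Omega$. By Chebyshev's inequality, the points at which \eqref{good} fails for some $j$ have measure at most
\[
\sum_{j\ge1}\big(K^{-\kappa}e^{-\kappa\gamma j/4}+K^{-1/2}2^{-j}\big).
\]
We fix $K$ so large that this is less than $\varepsilon$.

By (B), each generation has finitely many good cells, and the closure of a child lies in its parent. Let $S$ be the set of points that lie in a good cell of every generation. It is a compact subset of $\mathbf I$, and $|\mathbf I\setminus S|<\varepsilon$. Define
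\[
v=P_0+\sum_{\Omega\ \mathrm{good}}\chi_\Omega .
\]
By (C), the sum converges in $C^{0,1}$, and it has compact support in $\mathbf I$. We extend $S$ and $v-P_0$ periodically.

\medskip
\textbf{Step 3.} We prove (i) and (ii). Let $x\in\mathbf I\setminus S$, and let $j$ be the last generation in which $x$ lies in a good cell $\Omega$. The terms of later generations are supported in a compact subset of the union of the good cells of generation $j+1$. So $v=f_\Omega+\chi_\Omega$ near $x$. By (A), $v$ is $c_0K^{-1}e^{\gamma j/4}$-saddle at $x$.

Every point of $S$ lies in a good cell of generation $j+2$, or in a periodic translate of one, whose parent does not contain $x$. By (B),
\[
d(x)\ge K^{-1}(2C_1)^{-2(j+2)} .
\]
Thus $v$ is $c\,d(x)^{-\beta}$-saddle at $x$, where
\[
\beta=\min\Big\{1,\ \frac{\gamma}{8\log(2C_1)}\Big\}
\]
does not depend on $\varepsilon$. Near $\partial\mathbf I$ we have $v=P_0$, and $d$ is bounded below. This proves (i).

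The same reasoning shows that in a good cell of generation $j$, every partial sum of order at least $j$ is $c_0K^{-1}e^{\gamma j/4}$-saddle. By uniform convergence, so is $v$. A point of $S$ lies in such a cell for every $j$, so $v$ admits no test function there. This proves (ii).

\medskip
\textbf{Step 4.} We prove (iii). Let $|w-v|\le Cd^3$, and suppose that $D^2w$ is a finite measure in $\mathbf I$. Let $\Omega$ be a good cell of generation $j$ that meets $S$. Then
\[
\tilde w:=\rho^{-2}w\circ\Phi=P_0+e+\chi+e'+e'',
\]
where $e'$ comes from the good descendants of $\Omega$ and $e''$ comes from $w-v$. Each generation reduces the scale by a factor of at most $C\delta$, so $|e'|\le C\delta^2$ with $C$ independent of $\delta$. In $\Omega$ we have $d\le\operatorname{diam}\Omega\le\sqrt m\,\rho\,\mu_\Omega^{-1/2}\le\sqrt{mK}\,\rho$. Hence $|e''|=O(\rho)=O(2^{-j})$.

Since $\chi\psi_{ss}\equiv0$ and $\delta$ is small, for large $j$ we get
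\[
\int_{\mathbf I}\tilde w\,\psi_{ss}=\int_{\mathbf I}(1+e_{ss})\psi+\int_{\mathbf I}(e'+e'')\psi_{ss}\ge\frac12\int_{\mathbf I}\psi .
\]
On the other hand, changing variables shows that the left side is at most
\[
|T^{-1}|^2\,\frac{|D^2w|(\Omega)}{|\Omega|}\le\frac{|D^2w|(\Omega)}{\mu_\Omega|\Omega|}.
\]
Summing over these cells gives $|D^2w|(\mathbf I)\ge cK^{-1}e^{\gamma j/4}|S\cap\mathbf I|$ for all large $j$. This is a contradiction.
\end{proof}

\section{Singular solutions with H\"older phase}

\subsection{Proof of Theorem \ref{thm1}}

\begin{proof}
Let $m,\beta,S,d,v$ be given by Theorem \ref{thm3}. Set $n_0=m+2$ and $\alpha=\beta/3$. We work first in $\R^m$. Let $M\ge1$ and $V=Mv$. The constants below do not depend on $M$ or $k$.

\medskip
\textbf{Step 1.} We solve a penalized equation. Since $m=2p-1$ and $\arctan\mu\ge\frac\pi2-\frac1\mu$ for $\mu>0$, we have
\[
\lambda_p(X)\ge\mu\ \Rightarrow\ F(X)\ge\frac\pi2-\frac p\mu,\qquad
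\lambda_{p+1}(X)\le-\mu\ \Rightarrow\ F(X)\le\frac\pi2+\frac p\mu .
\]
By (i) and (ii) of Theorem \ref{thm3}, in the viscosity sense in all of $\R^m$,
\begin{equation}\label{relaxed}
\frac\pi2-\frac CMd^\beta\le F(D^2V)\le\frac\pi2+\frac CMd^\beta .
\end{equation}
For $k\ge1$ put
\[
d_k=d+\frac1k,\qquad \kappa_k=C_2\,d_k^{\beta-3},\qquad b_k=\frac1M\,(d^3+k^{-3}),
\]
so that $\frac14d_k^3\le Mb_k\le d_k^3$. We look for $u_k$, with $u_k-V$ periodic, that solves
\begin{equation}\label{pen}
F(D^2u_k)=\frac\pi2+\kappa_k(x)\,(u_k-V).
\end{equation}

The right side is continuous and strictly increasing in $u_k$, and the left side does not depend on $x$. So the comparison principle holds in this periodic class, by doubling of variables, and Perron's method applies \cite[Sections 3 and 4]{CIL92}.

We claim that $V+b_k$ is a supersolution if $C_2$ is large. Let $\varphi$ touch it from below at $x$, and let $y$ be a point of $S$ nearest to $x$. Then $\varphi-M^{-1}(|\cdot-y|^3+k^{-3})$ touches $V$ from below at $x$. Since $F$ is Lipschitz and $d$ is bounded, \eqref{relaxed} gives
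\[
F(D^2\varphi(x))\le\frac\pi2+\frac CM(d^\beta+d)\le\frac\pi2+\kappa_kb_k .
\]
In the same way, $V-b_k$ is a subsolution. Hence \eqref{pen} has a continuous viscosity solution with
\begin{equation}\label{close}
|u_k-V|\le M^{-1}d_k^3 .
\end{equation}

\medskip
\textbf{Step 2.} We estimate the phase. Write $V=MP_0+W$ and $u_k=MP_0+w_k$, where $W$ and $w_k$ are periodic and $\operatorname{Lip}W\le CM$. By \eqref{close}, for any $x$ and $h$,
\[
\Big|1-\frac{\kappa_k(x+h)}{\kappa_k(x)}\Big|\,|w_k-W|(x+h)\le\frac{d_k(x+h)^\beta}{M}\,\big|d_k(x+h)^{3-\beta}-d_k(x)^{3-\beta}\big|\le C|h| .
\]
Therefore, for $C_3$ large,
\[
\kappa_k(x+h)\,(w_k-W)(x+h)\ge\kappa_k(x)\,\big(w_k(x+h)-C_3M|h|-W(x)\big).
\]
This says that $MP_0+w_k(\cdot+h)-C_3M|h|$ is a subsolution of \eqref{pen}. By comparison, $\operatorname{Lip}w_k\le C_3M$.

Let $\phi_k$ be the right side of \eqref{pen}. It is a periodic Lipschitz function, and almost everywhere
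\[
\big|\phi_k-\tfrac\pi2\big|\le CM^{-1}d_k^\beta,\qquad |D\phi_k|\le CMd_k^{\beta-3}.
\]
Let $r=|x-y|\le1$ and $l=d_k(x)\ge d_k(y)$. If $r\ge l/2$, then $|\phi_k(x)-\phi_k(y)|\le CM^{-1}r^\beta$. If $r<l/2$, we interpolate between the two bounds:
\[
|\phi_k(x)-\phi_k(y)|\le C(M^{-1}l^\beta)^{1-\alpha}(Ml^{\beta-3}r)^\alpha=CM^{2\alpha-1}r^\alpha .
\]
Since $\alpha\le\frac13$, we conclude that $\|\phi_k-\frac\pi2\|_{C^\alpha}\le CM^{-1/3}$. We fix $M$ so that this is less than $\varepsilon/2$.

Along a subsequence, $u_k\to u$ and $\phi_k\to\phi$ uniformly. Then $u$ is a viscosity solution of $F(D^2u)=\phi$, the function $u-MP_0$ is periodic and Lipschitz, and
\[
\|\phi-\tfrac\pi2\|_{C^\alpha}<\varepsilon,\qquad \phi=\tfrac\pi2\ \text{ on }S,\qquad |u-Mv|\le M^{-1}d^3 .
\]
If $\varphi$ touched $u$ from above or below at $x_0\in S$, then $\varphi\pm|x-x_0|^2$ would touch $Mv$ there. This contradicts (ii), so (a) holds in $\R^m$. Part (b) follows from (iii) with $w=u/M$.

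\medskip
\textbf{Step 3.} We add variables. By hypothesis $|\Theta-\frac\pi2|<(n-m)\frac\pi2$, so there is $\lambda\in\R$ with $(n-m)\arctan\lambda=\Theta-\frac\pi2$. On $\R^m\times\R^{n-m}$ consider
\[
\hat u(x,x')=u(x)+\tfrac\lambda2|x'|^2,\qquad \hat\phi(x,x')=\phi(x)+\Theta-\tfrac\pi2,\qquad \hat S=S\times\R^{n-m}.
\]

Suppose that a function with Hessian $X$ touches $\hat u$ from above at $(x,x')$, and let $\eta>0$. Then a quadratic polynomial with Hessian $Z=X+\eta I-0\oplus\lambda I$ touches $u$, viewed as a function of $(x,x')$, from above. Since $u$ does not depend on $x'$, the $x'$-block of $Z$ is positive definite and the $x'$-gradient of the polynomial vanishes at the contact point. Minimizing in $x'$, we get a quadratic polynomial touching $u$ from above at $x$. Its Hessian is the Schur complement $Z'$, and $Z\ge Z'\oplus0$. Hence
\[
F(X+\eta I)\ge F(Z')+(n-m)\arctan\lambda\ge\hat\phi(x,x').
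\]
Letting $\eta\to0$ shows that $\hat u$ is a subsolution. The supersolution property is symmetric.

Property (a) passes to $\hat u$ by restricting test functions to $x'=\mathrm{const}$. Property (b) passes to $\hat u$ by integrating against a cutoff function in $x'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

\begin{proof}
Take the convergent subsequence $u_k,\phi_k$ from Step 2 above, and add variables as in Step 3. We drop the hats from the notation. The phases are Lipschitz and satisfy the required $C^\alpha$ bound. The periodic parts of the $u_k$ are bounded in $C^{0,1}$, and $u_k\to u$ uniformly.

The total variation of the Hessian in an open set is lower semicontinuous under uniform convergence. It is infinite for $u$ in $(0,1)^n$, which gives (a).

Fix $t>0$. Suppose that for infinitely many $k$, a paraboloid with Hessian $\pm tI$ touches $u_k$ in $B_1(x_k)$ at a point $x_k\in S\cap[0,1]^n$. The slopes at the contact points are bounded. So a subsequence of these paraboloids converges to one that touches $u$ at a point of $S$, contrary to Theorem \ref{thm1}. For large $k$ the contact set therefore misses $S$, and (b) follows.
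\end{proof}

\appendix
\section{Laminates with indefinite Hessian}

Here we show that smooth perturbations can equalize the sizes of the eigenvalues with an arbitrarily small loss in the determinant. The reason is that $\cM$ contains whole rank-one lines, along which the determinant is constant.

\begin{lemma}\label{lam}
Let $A\in\cM$ and $\varepsilon>0$. There is $\psi\in C_c^\infty(\mathbf I)$ such that $A+D^2\psi\in\cM$ everywhere and
\[
\int_{\mathbf I}\log\gap(A+D^2\psi)\ge\frac1m\log|\det A|-\varepsilon .
\]
\end{lemma}

\begin{proof}
Let $\cG(A)\in(-\infty,+\infty]$ be the supremum of the left side over all $\psi\in C_c^\infty(\mathbf I)$ with $A+D^2\psi\in\cM$. The function $\cG$ is lower semicontinuous on $\cM$, and $\cG\ge\log\gap$.

\medskip
\textbf{Step 1.} If $s\,A^{-1}[\nu]>0$, then $\cG(A+s\,\nu\otimes\nu)\ge\cG(A)$.

Put $A(t)=A+ts\,\nu\otimes\nu$ for $t\ge0$. Then
\[
A(t)^{-1}=A^{-1}-\frac{ts}{1+tsA^{-1}[\nu]}\,A^{-1}\nu\otimes A^{-1}\nu
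\]
is bounded. So $A(t)\in\cM$ and $\gap A(t)\ge c>0$ for all $t\ge0$.

Given a small $\theta>0$, choose a smooth $1$-periodic function $f$ with $f''\ge-1$ and with $f''=-1$ on an interval of length $1-\theta$. Choose a cutoff $0\le\zeta\le1$ in $C_c^\infty(\mathbf I)$ that equals $1$ on an open set of measure at least $1-\theta$. For $\psi_j=s\,j^{-2}\zeta(y)f(j\,\nu\cdot y)$ we have
\[
A(1)+D^2\psi_j=A\big(1+\zeta f''(j\,\nu\cdot y)\big)+O(1/j).
\]
For large $j$, this matrix has gap at least $c/2$ everywhere. It equals $A$ on an open set of measure at least $1-3\theta$. Fill that set, up to measure $\theta$, by finitely many disjoint cubes, and add in each of them a rescaled copy of a fixed competitor for $\cG(A)$. Letting $\theta\to0$ and then taking the supremum over the competitor proves the claim.

\medskip
\textbf{Step 2.} If $\nu\ne0$ and $A^{-1}[\nu]=0$, then $\cG(A+s\,\nu\otimes\nu)=\cG(A)$ for all $s$.

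The matrix $A'=A+s\,\nu\otimes\nu$ has the same determinant and signature as $A$, and $(A')^{-1}[\nu]=0$. Let $s\neq0$. Since $(A')^{-1}$ is nondegenerate, there are $\nu_j\to\nu$ with $s\,(A')^{-1}[\nu_j]>0$. The matrices $A_j=A'-s\,\nu_j\otimes\nu_j$ converge to $A$. For large $j$,
\[
s\,A_j^{-1}[\nu_j]=\frac{s\,(A')^{-1}[\nu_j]}{1-s\,(A')^{-1}[\nu_j]}>0 .
\]
By Step 1 and lower semicontinuity, $\cG(A')\ge\liminf\cG(A_j)\ge\cG(A)$. Exchanging $A$ and $A'$ gives equality.

\medskip
\textbf{Step 3.} The function $\cG$ is constant on $\mathcal N=\{X\in\cM:|\det X|=|\det A|\}$.

The manifold $\mathcal N$ is an orbit of $SL(m,\R)$ acting by congruence, so it is connected. Its tangent space at $X$ is $\{Z:\operatorname{tr}(X^{-1}Z)=0\}$. A quadratic form that vanishes on the null cone of the indefinite form $X^{-1}$ is a multiple of $X^{-1}$. So this tangent space has a basis $\nu_1\otimes\nu_1,\dots,\nu_r\otimes\nu_r$ with $X^{-1}[\nu_i]=0$.

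For $X'$ near $X$, write $X'=g^TXg$, where $g=g(X')$ is smooth and $g(X)=I$. Then $\nu_i(X')=g^T\nu_i$ is null for $(X')^{-1}$. Starting from $X$, apply successively the moves
\[
X'\longmapsto X'+s_i\,\nu_i(X')\otimes\nu_i(X'),\qquad i=1,\dots,r .
\]
This defines a smooth map of $(s_1,\dots,s_r)$ into $\mathcal N$, whose differential at $0$ is invertible. By Step 2, $\cG$ is constant on its image. Thus $\cG$ is locally constant on $\mathcal N$, and hence constant.

Finally, $\mathcal N$ contains $\mu A_0$ with $\mu=|\det A|^{1/m}$. Therefore $\cG(A)=\cG(\mu A_0)\ge\log\mu$.
\end{proof}

\end{document}
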